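\documentclass[12pt]{amsart}

\usepackage{fullpage}
\usepackage{amssymb,amsmath,amsfonts,amsthm}

\newtheorem{alphtheorem}{Theorem}
\renewcommand{\thealphtheorem}{\Alph{alphtheorem}}
\newtheorem{problem}{Problem}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}

\def\S{\mathcal{S}}
\def\A{\mathcal{A}}
\def\B{\mathcal{B}}
\def\C{\mathcal{C}}
\def\F{\mathcal{F}}
\def\G{\mathcal{G}}
\def\M{\mathcal{M}}
\def\T{\mathcal{T}}
\def\KG{\operatorname{KG}}

\title{Thresholds for extremal $G$-free induced subgraphs of Kneser graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A family of $k$-subsets of $[n]$ is $G$-free if the subgraph it induces in the Kneser graph $\KG_{n,k}$ contains no copy of $G$. Alishahi and Taherkhani found the largest $G$-free families for all $n$ beyond an unspecified threshold $N(G,k)$. We show that this threshold is linear in $k$ for every graph $G$. More precisely, $N(G,k)\leq(\max\{\theta(G),\kappa_q\}+o(1))k$, where $q=\chi(G)$, $\theta(G)$ is a fractional precoloring parameter, and $\kappa_q$ depends only on $q$. The coefficient is best possible whenever $G$ contains $K_q$, in particular for all bipartite graphs. We prove that $\kappa_q\leq 4q/3$ and $\kappa_q=(1+o(1))q$. For large $k$, this extends the ranges of Frankl and of Frankl and Kupavskii in the Erd\H{o}s matching conjecture. For large $k$ we also find the threshold exactly for all complete bipartite graphs, and for all complete $q$-partite graphs whose parts have more than $q/3+1$ vertices.
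\end{abstract}

\maketitle

\section{Introduction and Main Results}

For positive integers $n\geq k$, write $[n]=\{1,\ldots,n\}$ and let $\binom{[n]}{k}$ be the family of $k$-subsets of $[n]$. Joining every two disjoint members of this family gives the {\it Kneser graph} $\KG_{n,k}$. The {\it star} $\S_i$ consists of all $k$-sets containing $i$. For an $s$-set $L\subseteq[n]$, the {\it $s$-constellation} $C(L)$ consists of all $k$-sets meeting $L$. By the Erd\H{o}s-Ko-Rado theorem~\cite{EKR}, the stars are the only largest independent sets of $\KG_{n,k}$ when $n>2k$.

Throughout, $G$ is a fixed graph with $m$ vertices and chromatic number $q\geq2$, and $s=q-1$. Let $\eta=\eta(G)$ be the least size of a color class in a proper $q$-coloring of $G$, and call a color class of this size a {\it small class}. A family $\A\subseteq\binom{[n]}{k}$ is {\it $G$-free} if $G$ is not a subgraph of $\KG_{n,k}[\A]$. An $s$-constellation together with $\eta-1$ further pairwise intersecting sets is $G$-free, and for large $n$ nothing is better.

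\begin{alphtheorem}[Alishahi and Taherkhani~\cite{AT}]\label{thm:AT}
For every $k\geq2$ there is an $N$ such that, for all $n\geq N$, every $G$-free family $\A\subseteq\binom{[n]}{k}$ satisfies
\begin{equation}\label{eq:main}
|\A|\leq\binom nk-\binom{n-s}{k}+\eta-1,
\end{equation}
with equality only if $\A$ contains an $s$-constellation.
\end{alphtheorem}

Let $N(G,k)$ be the least such $N$. No estimate for general $G$ is given in~\cite{AT}. This paper is about the following question, which is also pointed out in~\cite{GMNPV}.

\begin{problem}
Determine $N(G,k)$.
\end{problem}

Earlier work on it concerns three kinds of graphs.

\begin{itemize}
\item For $G=K_{r,t}$, inequality~\eqref{eq:main} for large $n$ is due to Katona and Nagy~\cite{KN}. A bound on $N(K_{r,t},k)$ that is quadratic in $k$ appears in~\cite{AT}.

\item For $G=K_{1,t}$, the problem was posed by Gerbner {\it et al.}~\cite{GLPPS}, who showed that $N(K_{1,2},k)=2k+2$ for $k\geq3$. Bounds of order $kt^{1/(k-1)}$ were proved in~\cite{AT} and by Chau, Ellis, Friedgut and Lifshitz~\cite{CEFL}.

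\item For $G=K_{s+1}$, the problem is part of the Erd\H{o}s matching conjecture~\cite{Erdos}, which predicts $N(K_{s+1},k)=(s+1+o(1))k$ as $k\to\infty$. Frankl~\cite{Frankl13} proved the bound $(2s+1)k-s$, and Frankl and Kupavskii~\cite{FK} obtained~\eqref{eq:main} for $n\geq\frac53sk-\frac23s$ when $s$ exceeds an absolute constant. When $s$ is large in terms of $k$, the conjecture was recently proved by Chi, Sun and Wang~\cite{CSW}, after work of Cao, Liu and Zhang~\cite{CLZ}. Our results concern the opposite regime. (A proof of the whole conjecture is claimed in~\cite{Mishra}. The later papers~\cite{CLZ,CSW} treat it as open, and so do we.)
\end{itemize}
Stability versions of Theorem~\ref{thm:AT}, again for $n$ large in terms of $k$, can be found in~\cite{GMNPV,Tah}.

Our answer involves two parameters. The first measures how much room is needed to complete $\eta$ given sets to a copy of $G$. A {\it region} is a finite union of intervals $[x,y)\subseteq[0,1)$. For $h\geq\eta$ and $0<\alpha<1$, call $G$ {\it $(h,\alpha)$-extendable} if, for all regions $R_1,\ldots,R_h$ of length at most $\alpha$, there are a small class $U$, an injection $f\colon U\to[h]$ and regions $X_v$, $v\in V(G)$, such that
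\begin{itemize}
\item $X_u=R_{f(u)}$ for $u\in U$, and $X_v$ has length at least $\alpha$ for $v\notin U$;
\item adjacent vertices receive disjoint regions.
\end{itemize}
This property survives a decrease of $\alpha$. Put
$$\theta(G)=\inf\{1/\alpha\colon G\text{ is $(\eta,\alpha)$-extendable}\}.$$
Then $2\leq\theta(G)\leq\eta+s$. For example, $\theta(G)=\eta+s$ for complete multipartite graphs, and $\theta(G)=3$ for even cycles.

The second parameter depends only on $q$. For $\F\subseteq2^{[n]}$ and $0<p<1$, let
$$\mu_p(\F)=\sum_{A\in\F}p^{|A|}(1-p)^{n-|A|}\qquad\text{and}\qquad d_p(\F)=1-\mu_p(\F).$$
Families $\F_1,\ldots,\F_q$ are {\it cross-dependent} if there are no pairwise disjoint sets $A_1\in\F_1,\ldots,A_q\in\F_q$. A family is {\it $q$-dependent} if $q$ copies of it are cross-dependent. Let $\kappa_q$ be the infimum of $1/p$ over all $p$ such that
\begin{equation}\label{eq:biased}
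d_p(\F)\geq(1-p)^{q-1}\quad\text{for all $n$ and all $q$-dependent }\F\subseteq2^{[n]}.
\end{equation}
The family of all sets with more than $n/q$ elements shows that $\kappa_q\geq q$.

\begin{theorem}\label{thm:main}
For every graph $G$ with $\chi(G)=q\geq2$, as $k\to\infty$,
$$(\theta(G)-o(1))k\leq N(G,k)\leq(\max\{\theta(G),\kappa_q\}+o(1))k.$$
If $G$ contains $K_q$, then $N(G,k)=(\max\{\theta(G),\kappa_q\}+o(1))k$.
\end{theorem}

The results of~\cite{Frankl13} and~\cite{FK} give $\kappa_q\leq2q-1$ and, for large $q$, $\kappa_q\leq\frac53(q-1)$. We improve both bounds, the second to its optimal coefficient.

\begin{theorem}\label{thm:kappa}
We have $\kappa_2=2$ and $\kappa_q\leq4q/3$ for all $q\geq3$. Moreover, $\kappa_q=(1+o(1))q$ as $q\to\infty$.
\end{theorem}

Thus $N(G,k)=(\theta(G)+o(1))k$ for every bipartite graph and for every graph with $\theta(G)\geq4q/3$. Taking $G=K_{s+1}$ gives new cases of the Erd\H{o}s matching conjecture for every $s\geq2$.

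\begin{corollary}
Let $\varepsilon>0$ and $s\geq2$, and let $k$ be large in terms of $\varepsilon$ and $s$. If $n\geq(\frac43(s+1)+\varepsilon)k$, then the $s$-constellations are the only largest subfamilies of $\binom{[n]}{k}$ without $s+1$ pairwise disjoint members. If $s\geq s_0(\varepsilon)$, then $n\geq(1+\varepsilon)sk$ suffices.
\end{corollary}

When the color classes are not too small, we can remove the error term.

\begin{theorem}\label{thm:exact}
Suppose that $\eta+s>\kappa_q$. Then, for all sufficiently large $k$,
$$N(G,k)\leq\eta k+s(k+1),$$
with equality if $G$ is complete multipartite.
\end{theorem}

By Theorem~\ref{thm:kappa}, the hypothesis holds if $q=2$ and $\eta\geq2$, if $\eta>q/3+1$, and if $\eta\geq\varepsilon q$ and $q\geq q_0(\varepsilon)$. In particular,
$$N(K_{r,t},k)=(r+1)k+1\qquad\text{for $2\leq r\leq t$ and large $k$.}$$
For large $k$ and $n\geq\eta k+s(k+1)$, the finer description of the extremal families in~\cite{AT} also persists. Namely, $\eta-1$ sets may be added to $C(L)$ exactly when they span no copy of a graph $G[W]$ with $\chi(G-W)\leq s$, since there is room to give each color class of $G-W$ its own $(k+1)$-set through a point of $L$.

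The last theorem completes the list of complete bipartite graphs and solves the problem of Gerbner {\it et al.} for large $k$.

\begin{theorem}\label{thm:star}
For every $t\geq2$ and all sufficiently large $k$, we have $N(K_{1,t},k)=2k+2$.
\end{theorem}

Two gaps remain for large $k$. The Erd\H{o}s matching conjecture predicts that $\kappa_q=q$, and we do not prove this equality for any $q\geq3$. Also, the bounds of Theorem~\ref{thm:main} do not meet when $G$ contains no $K_q$ and $\theta(G)<\kappa_q$.

\section{Proof of Main Results}

\subsection{Preliminaries}

For a family $\F$ on a ground set $V$ and $i\in V$, the families $\F(\bar i)=\{A\in\F\colon i\notin A\}$ and $\F(i)=\{A\setminus\{i\}\colon i\in A\in\F\}$ are taken on the ground set $V\setminus\{i\}$. Hence
$$d_p(\F)=(1-p)d_p(\F(\bar i))+p\,d_p(\F(i)).$$
We write $\F^\uparrow$ for the family of subsets of $V$ containing a member of $\F$, and call $\F$ {\it increasing} if $\F=\F^\uparrow$. We need the Kruskal--Katona theorem, in Lov\'asz's form, and a sharp threshold inequality.

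\begin{alphtheorem}[\cite{Katona,Kruskal}]\label{thm:KK}
Let $1\leq k\leq l$ and let $x\geq l$ be real. The members of a family of at least $\binom xl$ sets of size $l$ have at least $\binom xk$ distinct $k$-subsets.
\end{alphtheorem}

\begin{alphtheorem}[Talagrand~\cite{Tal}]\label{thm:Tal}
There is an absolute constant $c_0>0$ with the following property. If $\F$ is increasing, $0<t,\varepsilon<1$, and $d_t(\F(\bar i))-d_t(\F(i))\leq\varepsilon$ for all $i$, then $\frac{d}{dt}\mu_t(\F)\geq c_0\log(1/\varepsilon)\mu_t(\F)d_t(\F)$.
\end{alphtheorem}

The next two lemmas compare two values of $p$. The inequality $D\geq0$ in the first is classical, and the idea of deriving stability from it is due to Ellis, Keller and Lifshitz~\cite{EKL}. We prove the forms that we use.

\begin{lemma}\label{lem:deficit}
Let $0<p<p'<1$, define $\rho>1$ by $(1-p)^\rho=1-p'$, and put
$$D(\F)=d_p(\F)^\rho-d_{p'}(\F),\qquad H(x,y)=((1-p)x+py)^\rho-(1-p')x^\rho-p'y^\rho.$$
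Then $H(x,y)>0$ for $0<y<x$. If $\F$ is increasing, then $D(\F)\geq0$, and for every $i$,
$$D(\F)=(1-p')D(\F(\bar i))+p'D(\F(i))+H\big(d_p(\F(\bar i)),d_p(\F(i))\big),$$
where all three terms are nonnegative.
\end{lemma}

\begin{proof}
The identity is immediate. The function $H$ is homogeneous and $H(1,0)=H(1,1)=0$. The derivative of $H(1,y)$ has the sign of $p((1-p)/y+p)^{\rho-1}-p'$, which strictly decreases in $y$. So $H(1,y)>0$ for $0<y<1$. Since $D=0$ when the ground set is empty, the rest follows by induction.
\end{proof}

Applying Lemma~\ref{lem:deficit} to $\F^\uparrow$ shows that~\eqref{eq:biased} holds for every $p<1/\kappa_q$.

\begin{lemma}\label{lem:stab}
Fix $0<p<p'<1$ and an integer $r\geq0$. Suppose that a sequence of increasing families $\F$ satisfies
$$d_p(\F)\leq(1-p)^r+o(1)\qquad\text{and}\qquad d_{p'}(\F)\geq(1-p')^r-o(1).$$
Then there are $r$-sets $L$ with $\mu_p(\{A\in\F\colon A\cap L=\varnothing\})=o(1)$.
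\end{lemma}

\begin{proof}
By Lemma~\ref{lem:deficit}, $D(\F)\to0$ and $d_p(\F)\to(1-p)^r$. This settles the case $r=0$. Let $r\geq1$ and use induction.

For $t\in[p,p']$ put $\rho_t=\log(1-t)/\log(1-p)$. Lemma~\ref{lem:deficit} gives $d_{p'}(\G)^{\rho_t/\rho}\leq d_t(\G)\leq d_p(\G)^{\rho_t}$ for every increasing $\G$. It also gives $D(\G)=o(1)$ for $\G\in\{\F,\F(\bar i),\F(i)\}$. For these families, therefore,
$$d_t(\G)=d_p(\G)^{\rho_t}+o(1),\quad\text{uniformly in $i$ and $t$.}$$
In particular, $\mu_t(\F)$ stays away from $0$ and $1$.

Write $x_i=d_p(\F(\bar i))$ and $y_i=d_p(\F(i))$. If $\max_i(x_i-y_i)\to0$ along a subsequence, then Theorem~\ref{thm:Tal} makes $\frac d{dt}\mu_t(\F)$ tend to infinity uniformly on $[p,p']$, which is absurd. So we may choose $i$ with $x_i-y_i$ bounded away from $0$. As $H(x_i,y_i)\leq D(\F)\to0$, compactness forces $y_i\to0$. Then also $d_{p'}(\F(i))\leq y_i\to0$. Hence $\F(\bar i)$ satisfies the hypothesis with $r-1$ in place of $r$, and we add $i$ to the set given by induction.
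\end{proof}

\subsection{Proofs}

The upper bounds in Theorems~\ref{thm:main} and~\ref{thm:exact} come from the following lemma.

\begin{lemma}\label{lem:structure}
Let $G$ be $(h,\alpha)$-extendable and let $0<\alpha_1<\min\{\alpha,1/\kappa_q\}$. If $k$ is large enough and $n\geq k/\alpha_1$, then for every $G$-free $\A\subseteq\binom{[n]}k$ with $|\A|\geq\binom nk-\binom{n-s}k$ there is an $s$-set $L$ such that $|\A\setminus C(L)|<h$.
\end{lemma}

\begin{proof}
Otherwise there is a sequence of counterexamples with $k\to\infty$ and $k/n\to\alpha_0\in[0,\alpha_1]$. Asymptotic notation refers to this sequence. Fix $\alpha_0<p<p'<1/\kappa_q$, and note that $p<1/q$.

\begin{claim}\label{cl:global}
There is an $s$-set $L$ such that $\B=\A\setminus C(L)$ satisfies $\mu_p(\B^\uparrow)=o(1)$.
\end{claim}

\begin{proof}
At most $\binom{n-s}k$ sets of size $k$ lie outside $\A$. By Theorem~\ref{thm:KK}, for each $l\geq k$ at most $\binom{n-s}{l}$ sets of size $l$ lie outside $\A^\uparrow$. The sets of size less than $k$ have $\mu_p$-measure $o(1)$, so $d_p(\A^\uparrow)\leq(1-p)^s+o(1)$.

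The sets containing at least $m$ members of $\A$ form a $q$-dependent family, because $\A$ is $G$-free. Let $p''=p'/(1-k^{-1/2})$, which is eventually less than $1/\kappa_q$. By~\eqref{eq:biased}, a $\mu_{p''}$-random set contains fewer than $m$ members of $\A$ with probability at least $(1-p'')^s$. Deleting each of its points independently with probability $k^{-1/2}$ produces a $\mu_{p'}$-random set. Hence
$$d_{p'}(\A^\uparrow)\geq(1-p'')^s-m(1-k^{-1/2})^k=(1-p')^s-o(1),$$
and Lemma~\ref{lem:stab} applies.
\end{proof}

Let $n'=n-s$ and assume that $[n]\setminus L=[n']$. Put $b=|\B|$, so $b\geq h\geq\eta$. Let $\M$ consist of the $(k-1)$-sets $M\subseteq[n']$ such that $M\cup\{i\}\notin\A$ for some $i\in L$, and let $\omega=|\M|/\binom{n'}{k-1}$. Since $|\A|\geq|C(L)|$,
\begin{equation}\label{eq:missing}
|\M|\leq b.
\end{equation}
We shall use the following observation three times.

\begin{itemize}
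\item[$(*)$] If $X\subseteq[n']$ contains $\eta$ members of $\B$ and $n'-|X|\geq sk$, then $\M$ contains at least a proportion $1/(2s)$ of the $(k-1)$-subsets of $[n']\setminus X$.
\end{itemize}

Indeed, take $s$ disjoint $k$-subsets of $[n']\setminus X$. If each had $m$ subsets of size $k-1$ outside $\M$, we could attach a different point of $L$ to each and obtain a copy of $G$. So one of them has at least half of its $(k-1)$-subsets in $\M$. Averaging over all choices gives $(*)$.

Let $l=\lfloor pn'\rfloor$. For $\C\subseteq\B$, let $\sigma(\C)$ be the proportion of $l$-subsets of $[n']$ that contain a member of $\C$.

\begin{claim}\label{cl:gain}
There is a constant $c>0$ such that, for large $k$, we have $\omega\leq e^{-ck}\sigma(\C)$ for all $\C\subseteq\B$ with $|\C|\geq b/4$.
\end{claim}

\begin{proof}
Let $j\in\{0,\ldots,k\}$ be least with $\lceil b/4\rceil\geq\binom{n'-j}{k-j}$. Theorem~\ref{thm:KK}, applied to complements, shows that for each $r\geq k$ at least $\binom{n'-j}{r-j}$ subsets of $[n']$ of size $r$ contain a member of $\C$. Thus
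$$\sigma(\C)\geq\pi:=\prod_{i=0}^{j-1}\frac{l-i}{n'-i}\qquad\text{and}\qquad\mu_p(\B^\uparrow)\geq p^j-o(1).$$
By Claim~\ref{cl:global}, $j\to\infty$. Each factor of $\pi$ is at least $(l-k)/n'$, which is bounded away from $0$. So~\eqref{eq:missing} and the minimality of $j$ give
\begin{equation}\label{eq:omega}
\omega\leq\frac{4\binom{n'-j+1}{k-j+1}}{\binom{n'-1}{k-1}}=4\prod_{i=1}^{j-2}\frac{k-i}{n'-i}=O\big((k/l)^{j-2}\pi\big).
\end{equation}
As $k/l\to\alpha_0/p<1$, it remains to show that $j=\Omega(k)$.

Choose a random set $X\subseteq[n']$ of size $l'=\lfloor n'/q\rfloor$, and then a random $l$-subset of $X$. By $(*)$ and Markov's inequality, $X$ contains $\eta$ members of $\B$ with probability at most $2s\omega$. Therefore
$$\pi\leq\sigma(\B)\leq2s\omega+\eta(l/l')^k.$$
Here $\omega=o(\pi)$ by~\eqref{eq:omega}, and $l/l'\to pq<1$. So $\pi=e^{-\Omega(k)}$. Since the factors of $\pi$ are bounded away from $0$, we get $j=\Omega(k)$.
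\end{proof}

If $\alpha_0=0$, apply $(*)$ to the union of $\eta$ members of $\B$. This gives $\omega\geq\frac1{2s}\binom{n'-\eta k}{k-1}/\binom{n'}{k-1}=e^{-o(k)}$, contrary to Claim~\ref{cl:gain}. So $\alpha_0>0$.

Let $\B'$ consist of the $B\in\B$ with $\big||B\cap[t]|-kt/n'\big|\leq n^{2/3}$ for all $t\leq n'$. Under a random relabeling of $[n']$, each $B$ has this property with probability $1-o(1)$, by Hoeffding's inequality. We may thus assume that $|\B'|=(1-o(1))b$, and so $|\B'|\geq\max\{h,b/2\}$. Call $T\subseteq[t]$ {\it heavy at $t$} if at least $h$ members $B\in\B'$ have $B\cap[t]=T$. The empty set is heavy at $0$. Fix a sufficiently small $\gamma>0$, put $t_1=\lfloor(1-\gamma)n'\rfloor$, and let $\C$ consist of the $B\in\B'$ for which $B\cap[t_1]$ is heavy at $t_1$. After passing to a subsequence, one of two cases holds throughout.

\medskip
\noindent{\bf (I)} $|\C|\geq b/4$. If an $l$-set $Y$ contains a member of $\C$, then $X=Y\cup([n']\setminus[t_1])$ contains $h$ members of $\B$, and $|X|\leq n'/q$ because $\gamma$ is small. By $(*)$, the proportion of $(k-1)$-subsets of $[n']\setminus Y$ lying in $\M$ is at least
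$$\frac1{2s}\Big(1-\frac{\gamma n'+1}{n'-l-k}\Big)^k\geq e^{-ck/2},$$
again because $\gamma$ is small. Averaging over all $l$-sets $Y$ gives $\omega\geq e^{-ck/2}\sigma(\C)$, contrary to Claim~\ref{cl:gain}.

\medskip
\noindent{\bf (II)} $|\C|<b/4$. For each of at least $b/4$ sets $B\in\B'$ there is a $t<t_1$ such that $B\cap[t]$ is heavy at $t$ and $B\cap[t+1]$ is not heavy at $t+1$. Each pair $(t,B\cap[t])$ arises in this way from fewer than $2h$ sets $B$. Hence, for some $t<t_1$ and some $r$, there is a family $\T$ of at least $b/(8hn^2)$ sets of size $r$ that are heavy at $t$. We may assume that $t/n$ converges. If the limit is $0$, then $|\T|\leq2^t=e^{o(n)}$, and we replace $t,r,\T$ by $0,0,\{\varnothing\}$. In either event, since $\alpha_0<1/q$,
$$|\T|\geq be^{-o(n)},\qquad r=\alpha_0t+o(n),\qquad qr\leq t.$$
Put $P=[n']\setminus[t]$. Then $|P|\geq\gamma n'$ and $k-r=(\alpha_0+o(1))|P|\leq\alpha|P|$.

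Fix $T\in\T$ and $h$ members $T\cup R_1,\ldots,T\cup R_h$ of $\B$, where $R_i\subseteq P$. View the points of $P$ as consecutive intervals of length $1/|P|$, and let $U$, $f$ and the $X_v$ be given by extendability. The regions $X_v$ cut each cell of the Venn diagram of the $R_i$ into at most $2^m$ pieces. Rounding each piece down to a whole number of points of its cell, we may take $X_v\subseteq P$ with $|X_v|\geq\alpha|P|-2^{h+m}$ for $v\notin U$. As $0<\alpha_0<\alpha$, each such $X_v$ has at least
$$Q=\binom{\lceil\alpha|P|\rceil-2^{h+m}}{k-1-r}=e^{\Omega(n)}$$
subsets of size $k-1-r$.

Take a proper coloring $g\colon V(G)\setminus U\to L$. Choose pairwise disjoint $r$-sets $T_i\subseteq[t]\setminus T$, $i\in L$, uniformly at random. Independently, for each $v\notin U$ choose a uniformly random $(k-1-r)$-set $Z_v\subseteq X_v$, and put $M_v=T_{g(v)}\cup Z_v$. Send $u\in U$ to $T\cup R_{f(u)}$ and $v\notin U$ to $M_v\cup\{g(v)\}$. This is a homomorphism from $G$ to $\KG_{n,k}$, and it is injective with probability at least $1-m^2/Q\geq1/2$. Since $\A$ is $G$-free,
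$$\sum_{M\in\M}\sum_{v\notin U}\Pr(M_v=M)\geq\frac12.$$
Each term is at most $1/\big(Q\binom{t-r}{r}\big)$. It vanishes unless $M\cap[t]$ is an $r$-set disjoint from $T$, and for a given $M$ this happens for at most $\binom{t-r}r$ sets $T$. Summing over $T\in\T$ gives $m|\M|/Q\geq|\T|/2$. So $|\M|\geq be^{\Omega(n)}$, contrary to~\eqref{eq:missing}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $0<\alpha_1<1/\max\{\theta(G),\kappa_q\}$, and apply Lemma~\ref{lem:structure} with $h=\eta$ and any $\alpha\in(\alpha_1,1/\theta(G))$. Its conclusion $|\A\setminus C(L)|\leq\eta-1$ implies~\eqref{eq:main}, with equality only if $C(L)\subseteq\A$. This proves the upper bound.

For the lower bound, fix $1/\theta(G)<\alpha<\alpha'<1$ and regions $R_1,\ldots,R_\eta$ witnessing that $G$ is not $(\eta,\alpha)$-extendable. Let $n=\lceil k/\alpha'\rceil$ and $L=[n]\setminus[n-s]$, and view the points of $[n-s]$ as consecutive intervals of length $1/(n-s)$. For large $k$ there are distinct $k$-sets $B_1,\ldots,B_\eta\subseteq[n-s]$ with a common point such that $B_i$ covers $R_i$. Suppose that $C(L)\cup\{B_1,\ldots,B_\eta\}$ spans a copy of $G$. The vertices placed on the $B_i$ form an independent set $U$ with $\chi(G-U)\leq s$, so $U$ is a small class. The other sets of the copy, with $L$ removed, have length at least $(k-s)/(n-s)\geq\alpha$. This contradicts the choice of the $R_i$. So~\eqref{eq:main} fails, and $N(G,k)>k/\alpha'$.

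Finally, let $G$ contain $K_q$ and fix $p\in(1/\kappa_q,1)$. There are an $r$ and a $q$-dependent $\F\subseteq2^{[r]}$ with $\mu_p(\F)>1-(1-p)^s$. For $n=\lceil k/p\rceil$, the family $\{A\in\binom{[n]}k\colon A\cap[r]\in\F\}$ is $K_q$-free, hence $G$-free. It has $(\mu_p(\F)+o(1))\binom nk$ members, so it violates~\eqref{eq:main} for large $k$. Thus $N(G,k)>k/p$.
\end{proof}

We turn to Theorem~\ref{thm:kappa}. The plan is to attach a potential to each of $q$ cross-dependent families and to show, one point at a time, that the potentials add up to at least $1$. The rescaling $u\mapsto u/(1+\delta)$ below is the one that occurs in the poorman bidding games of Lazarus {\it et al.}~\cite{LLPSU}.

Let $0<p\leq1/4$, $a=p/(1-p)$ and $\lambda=-\log(1-p)=\log(1+a)$. Then $p\leq\lambda\leq(p+a)/2\leq a$. Define
$$\phi_0(u)=(1-p)^{1/u-1},\qquad
\phi(u)=\begin{cases}u\phi_0(a)/a&\text{if }0\leq u\leq a,\\ \phi_0(u)&\text{if }a\leq u\leq1.\end{cases}$$
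The function $\phi_0$ is concave for $u\geq\lambda/2$, hence on $[p,1]$, and $\phi_0(p)/p=\phi_0(a)/a$. So on $[p,a]$ the graph of $\phi$ is a chord of the graph of $\phi_0$. It follows that $\phi$ is a concave increasing bijection of $[0,1]$ and that $\phi\leq\phi_0$ on $[p,1]$. Let $\psi=\phi^{-1}$. For $u\in[0,1]$ and $\delta\geq0$, put
$$\Lambda(u,\delta)=u-\psi\big((1-p)\phi(u)+p\,\phi((u-\delta)_+)\big),$$
where $z_+=\max\{z,0\}$. This is nondecreasing in $\delta$.

\begin{lemma}\label{lem:loss}
The following inequalities hold.
\begin{itemize}
\item[(a)] $\Lambda(u,\delta)\leq u\delta/(1+\delta)$ if $\max\{u,\delta\}\geq a$.
\item[(b)] $\Lambda(u,\delta)\leq\delta(a+\delta)$.
\item[(c)] $\Lambda(u,\delta)\leq p\delta+\dfrac{\delta(u-\delta)}{4(1-s\delta)}$ if $q\geq3$, $p=\dfrac3{4q}$ and $\delta\leq a$.
\end{itemize}
\end{lemma}

\begin{proof}
For $u\leq a$ we have $\Lambda(u,\delta)=p\min\{u,\delta\}$. This gives (b), and also (a) when $\delta\geq a$.

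For $u\geq a$ put $\tau=1-\phi((u-\delta)_+)/\phi(u)\in[0,1]$. Then $u/(1+u\tau)\geq a/(1+a)=p$, so
$$\phi\Big(\frac u{1+u\tau}\Big)\leq\phi_0\Big(\frac u{1+u\tau}\Big)=\phi(u)(1-p)^\tau\leq\phi(u)(1-p\tau).$$
The right side is the argument of $\psi$ in the definition of $\Lambda$. Hence
\begin{equation}\label{eq:tau}
\Lambda(u,\delta)\leq\frac{u^2\tau}{1+u\tau}.
\end{equation}
Concavity of $\phi$ gives $u\tau\leq\delta$. This proves (a), and also (b) for $u\leq a+\delta$.

On $[\phi(a),1]$, the function $\phi_0'(\psi(z))=z(\lambda-\log z)^2/\lambda$ has second derivative $\frac2{\lambda z}(1-\lambda/\psi(z))\geq0$. By Jensen's inequality, $\psi((1-p)\phi(u)+p\phi(u-\delta))$ therefore has derivative at least $1$ in $u$ for $u\geq a+\delta$. So $\Lambda$ is nonincreasing in $u$ on that range. This completes (b) and reduces (c) to the case $u\leq a+\delta$.

Under the assumptions of (c), write $\delta=a(1-y)$ with $0\leq y\leq1$, and put $E=1+(3-4p)y$. From $4sa=3-a$ we get
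$$\frac1{4(1-s\delta)}=\frac{1-p}E.$$
Denote the right side of (c) by $\ell(u)$. It is affine in $u$, with $\ell(\delta)=p\delta$ and slope between $0$ and $a(1-p)=p$. So (c) holds for $u\leq a$.

It remains to treat $u=a(1+x)$ with $0\leq x\leq1-y$. The affine function $u\delta/(1+\delta)-\ell(u)$ vanishes at $u=(1+\delta)/q$ and has slope $\frac{\delta}{1+\delta}\cdot\frac{3(1-p)y}{E}$. Also $u-(1+\delta)/q=\frac a3(3x-1+4py)$. Thus
\begin{equation}\label{eq:excess}
\frac{u\delta}{1+\delta}-\ell(u)=\frac{ap}{1+\delta}\cdot\frac{y(1-y)(3x-1+4py)}E.
\end{equation}

Put $\xi=x/(1+x)\leq1/2$ and $S=(1+x)^2(e^{-\lambda\xi/a}-1+\xi)$. Since $u-\delta=a(x+y)\leq a$, we have $\tau=1-(x+y)e^{-\lambda\xi/a}$, that is, $u^2\tau=u\delta-a^2(x+y)S$. By~\eqref{eq:tau} and $u\tau\leq\delta\leq a$,
\begin{equation}\label{eq:saving}
\frac{u\delta}{1+\delta}-\Lambda(u,\delta)\geq\frac{u(\delta-u\tau)}{(1+\delta)(1+u\tau)}\geq\frac{ap}{1+\delta}(x+y)S.
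\end{equation}
The quotient $(e^{-\xi}-1+\xi)/\xi^2=\int_0^1(1-t)e^{-t\xi}\,dt$ is decreasing, so it is at least $4e^{-1/2}-2>27/64$. Since $\lambda/a\leq1-p/2$, we also have $e^{-\lambda\xi/a}-e^{-\xi}\geq\frac p2\xi e^{-\xi}\geq\frac p2\xi(1-\xi)$. Hence $S\geq\frac{27}{64}x^2+\frac p2x$. By~\eqref{eq:excess} and~\eqref{eq:saving}, it now suffices to prove
\begin{equation}\label{eq:poly}
\frac{y(1-y)(3x-1+4py)}{1+(3-4p)y}\leq(x+y)\Big(\frac{27}{64}x^2+\frac p2x\Big)
\end{equation}
for all $x\geq0$, $0\leq y\leq1$ and $0\leq p\leq1/4$.

The left side of~\eqref{eq:poly} equals $y(1-y)(3(x+y)/E-1)$, which is convex in $p$, and the right side is affine in $p$. So only the two endpoints need checking. For $p=0$ we may assume $x\geq1/3$. Using $3x-1\leq\frac94x^2$ and $(1+3y)^2-16y(1-y)=(5y-1)^2\geq0$, the left side is at most
$$\tfrac9{64}x^2(1+3y)\leq\tfrac{27}{64}x^2(x+y).$$
For $p=1/4$ we use $(1-y)(3x-(1-y))\leq\frac94x^2$ and $1+2y\geq\sqrt{8y}$. The left side is then at most $x^2\sqrt{81y/128}$. The right side is at least
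$$2\sqrt{xy}\cdot x\cdot2\sqrt{27x/512}=x^2\sqrt{108y/128}.$$
This proves~\eqref{eq:poly}.
\end{proof}

\begin{lemma}\label{lem:potential}
Let $0<p\leq1/4$ and $w_1,\ldots,w_q\geq1$. Suppose that either
\begin{itemize}
\item[(i)] $p=3/(4q)$ and all $w_i$ equal $1$, or
\item[(ii)] $a\sum_{i=1}^q(1+1/w_i)\leq1$.
\end{itemize}
Then all cross-dependent families $\F_1,\ldots,\F_q\subseteq2^{[n]}$ satisfy
$$\sum_{i=1}^qw_i\,\psi(d_p(\F_i))\geq1.$$
\end{lemma}

\begin{proof}
We use induction on $n$. If $n=0$, then some $\F_i$ is empty, and its term is at least $1$.

Let $n\geq1$ and $u_i=\psi(d_p(\F_i(\bar n)))$. The families $\F_i(\bar n)$ are cross-dependent, so $\sum_iw_iu_i=1+\delta$ with $\delta\geq0$. They remain cross-dependent when any one $\F_i(\bar n)$ is replaced by $\F_i(n)$. So $\psi(d_p(\F_i(n)))\geq(u_i-\delta/w_i)_+$, and therefore
$$\psi(d_p(\F_i))\geq u_i-\Lambda(u_i,\delta/w_i)\quad\text{for each }i.$$
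It suffices to show that $\sum_iw_i\Lambda(u_i,\delta/w_i)\leq\delta$.

If $\delta\geq a$, this follows from Lemma~\ref{lem:loss}(a), because $\Lambda(u_i,\delta/w_i)\leq\Lambda(u_i,\delta)\leq u_i\delta/(1+\delta)$. Let $\delta<a$. Under (i), Lemma~\ref{lem:loss}(c) bounds the sum by
$$qp\delta+\frac{\delta(1+\delta-q\delta)}{4(1-s\delta)}=\frac34\delta+\frac14\delta=\delta.$$
Under (ii), Lemma~\ref{lem:loss}(b) bounds it by $\delta\sum_i(a+\delta/w_i)\leq\delta$.
\end{proof}

For large $q$ we need two more results. The second was conjectured by Feige and proved in 2026, building on a theorem of Vlassis and Thomas~\cite{VT}. We use it only for the statement $\kappa_q=(1+o(1))q$.

\begin{alphtheorem}[Frankl~\cite{Frankl13}]\label{thm:shadow}
If $l\geq1$ and $\F\subseteq\binom{[n]}{l}$ has no $s+1$ pairwise disjoint members, then the members of $\F$ have at least $|\F|/s$ distinct subsets of size $l-1$.
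\end{alphtheorem}

\begin{alphtheorem}[Fu {\it et al.}~\cite{Fu}; Nie and Wei~\cite{NW}]\label{thm:Feige}
If $X$ is a finite sum of independent nonnegative random variables, each of mean at most $1$, then $\Pr(X<\mathbb EX+1)\geq1/e$.
\end{alphtheorem}

\begin{proof}[Proof of Theorem~\ref{thm:kappa}]
A $2$-dependent family contains at most one set of each complementary pair, so $\kappa_2=2$. For $q\geq3$ and $p=3/(4q)$ we have $a=3/(4q-3)\leq1/q$. By Lemma~\ref{lem:potential}(i), every $q$-dependent $\F$ satisfies $d_p(\F)\geq\phi(1/q)=(1-p)^s$. So $\kappa_q\leq4q/3$.

For the last assertion, fix $c\in(0,1)$ and put $p=c/q$. Suppose that for infinitely many $q$ there is a $q$-dependent $\F\subseteq2^{[n]}$ with
\begin{equation}\label{eq:counter}
d_p(\F)<(1-p)^s.
\end{equation}
We derive a contradiction as $q\to\infty$. Shifting preserves $q$-dependence and measure (see~\cite{Frankl87}). So we may assume that $\F$ is {\it shifted}: replacing a point of a member by a smaller point outside that member gives another member. Passing to $\F^\uparrow$, on a larger ground set if necessary, we may also assume that $\F$ is increasing and $n\geq q^2$.

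The first step is an approximate bound. It combines the truncation of shifted families, as in~\cite{FKjunta}, with the passage from fractional covers to small deviations due to Alon {\it et al.}~\cite{AFHRRS}.

\begin{claim}\label{cl:approx}
For every fixed $c'\in(0,1)$ we have $d_{c'/q}(\F)\geq1/e-o(1)$.
\end{claim}

\begin{proof}
Fix $\gamma>0$ such that $c'<1-2\gamma$ and $1/\gamma$ is an integer. Let $r=\lfloor\gamma^2q\rfloor$ and let $J>1/\gamma$ be a large fixed integer. Call $A\subseteq[n]$ {\it typical} if $A\cap[r/\gamma]=\varnothing$ and $|A\cap[t]|\leq t/q$ for all $t\geq Jr$. A $\mu_{c'/q}$-random set fails the first condition with probability at most $\gamma$. By Doob's inequality for the reverse martingale $|A\cap[t]|/t$, it fails the second with probability at most $q/((1-c')^2Jr)$, which is at most $\gamma$ for large $J$.

The {\it profile} of a typical set $A$ is the vector $(|A\cap[jr]|)_{j=1}^J\in\{0,\ldots,J\}^J$. Suppose that some convex combination of profiles of typical members of $\F$ has $j$th entry at most $(1-2\gamma)jr/q$ for every $j$. There are $O(1)$ possible profiles. Multiplying the coefficients by $q$ and rounding, we get typical $A_1,\ldots,A_q\in\F$, possibly with repetitions, such that
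$$\sum_i|A_i\cap[jr]|\leq(1-2\gamma)jr+O(1)\leq(j-1)r\qquad\text{for }1/\gamma<j\leq J.$$
Together with typicality, this gives $\sum_i|A_i\cap[t]|\leq t$ for every $t$. List the points of $A_1,\ldots,A_q$ in nondecreasing order, with multiplicity. The $t$th entry is at least $t$. Replacing it by $t$, for every $t$, produces $q$ pairwise disjoint members of the shifted family $\F$. This is impossible.

By the separation theorem, there are therefore $\omega_1,\ldots,\omega_J\geq0$ with $\sum_j\omega_jjr=1$ such that
$$W(A):=\sum_j\omega_j|A\cap[jr]|\geq(1-2\gamma)/q\quad\text{for all typical }A\in\F.$$
Under $\mu_{c'/q}$, the variable $W$ has mean $c'/q$. It is a sum of independent nonnegative variables, one for each point, each of mean at most $1/(qr)$. By Theorem~\ref{thm:Feige}, with probability at least $1/e$ we have $W<(c'+1/r)/q<(1-2\gamma)/q$. So $d_{c'/q}(\F)\geq1/e-2\gamma$ for large $q$, and $\gamma$ can be arbitrarily small.
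\end{proof}

Put $\F_0=\F$ and $\F_j=\F_{j-1}(\bar j)$. Let $x_j=d_p(\F_j)$ and $y_j=d_p(\F_{j-1}(j))$.

\begin{claim}\label{cl:links}
For every fixed $\beta\in(0,1)$ we have $\sum_{j\leq(1-\beta)q}y_j=o(q)$.
\end{claim}

\begin{proof}
Let $j\leq(1-\beta)q$. By~\eqref{eq:counter}, $x_j<(1-p)^{s-j}\leq e^{-c\beta}+o(1)$. As $\F$ is shifted, deleting a point from a member of $\F_j$ gives a member of $\F_{j-1}(j)$. Applying Theorem~\ref{thm:shadow} to each layer of $\F_j$, we obtain
$$1-x_j\leq\frac{sp}{1-p}(1-y_j)\leq c(1-y_j).$$
So $x_j-y_j\geq(1-c)(1-x_j)$, which is bounded below by a positive constant depending only on $c$ and $\beta$.

Fix $c'\in[(1+c)/2,1)$ and use Lemma~\ref{lem:deficit} with $p'=c'/q$, so that $\rho\to c'/c$. Convexity of $z^\rho$ and the inequality $\rho p\geq p'$ give, for large $q$,
$$H(x_j,y_j)\geq p'y_j\big(((1-p)x_j)^{\rho-1}-y_j^{\rho-1}\big)\geq\zeta y_j/q,$$
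where $\zeta>0$ depends on $c$ and $\beta$ but not on $c'$. Iterate Lemma~\ref{lem:deficit}, noting that $(1-p')^{j-1}\geq1/e$. With~\eqref{eq:counter} and Claim~\ref{cl:approx}, this yields
$$\frac{\zeta}{eq}\sum_{j\leq(1-\beta)q}y_j\leq D(\F)\leq e^{-c'}-e^{-1}+o(1).$$
The claim follows on letting $c'$ tend to $1$.
\end{proof}

Fix $K\geq1$ and $0<\beta\leq1/(9K)$ with $c(1+1/K+2\beta)<1$. By Claim~\ref{cl:links}, there is a $j\in[(1-2\beta)q,(1-\beta)q]$ with $y_j=o(1)$. For $i\leq j$ let
$$\G_i=\{A\subseteq[n]\setminus[j]\colon A\cup\{i\}\in\F\},\qquad z_i=d_p(\G_i).$$
Shiftedness gives $z_i\leq z_j=y_j$, so $Z:=p\sum_{i\leq j}z_i=o(1)$. Let $r=q-j\leq2\beta q$. The families $\G_1,\ldots,\G_j$ together with $r$ copies of $\F_j$ are cross-dependent. Give the former weight $K$ and the latter weight $1$. Condition (ii) of Lemma~\ref{lem:potential} holds for large $q$, so
\begin{equation}\label{eq:weighted}
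r\psi(x_j)+K\sum_{i\leq j}\psi(z_i)\geq1.
\end{equation}

The $z_i$ lie in the linear range of $\psi$, so $\psi(z_i)=pz_i/\phi_0(p)\leq epz_i$. Counting only sets with at most one point in $[j]$ gives $d_p(\F)\geq(1-p)^j(x_j+Z)$. By~\eqref{eq:counter},
$$x_j<(1-p)^{r-1}-Z\leq(1-p)^{r-1}e^{-Z}=(1-p)^{r+Z/\lambda-1}.$$
For large $q$ we have $r+Z/\lambda\leq1/a$ and $r\lambda+Z\leq3\beta$. Hence
$$r\psi(x_j)<\frac r{r+Z/\lambda}\leq1-\frac Z{3\beta}\leq1-3KZ.$$
The left side of~\eqref{eq:weighted} is thus less than $1-3KZ+eKZ\leq1$, a contradiction. So $\kappa_q\leq q/c$ for all large $q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
Since $\kappa_q\geq s+1$, we have $\eta\geq2$. Put $h=\eta+s+1$ and $\alpha=(1+h^{-3})/(\eta+s)$. We first check that $G$ is $(h,\alpha)$-extendable. Enlarge $h$ given regions to length exactly $\alpha$. By the Bonferroni inequality, two of them overlap in length at least $(h\alpha-1)/\binom h2\geq h^{-3}$. Any $\eta$ of the regions that include these two have a union of length at most $\eta\alpha-h^{-3}=1-s\alpha$. This leaves room for $s$ disjoint regions of length $\alpha$, one for each remaining color class.

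Let $n\geq\eta k+s(k+1)$, and let $\A$ be $G$-free with $|\A|\geq\binom nk-\binom{n-s}k$. Lemma~\ref{lem:structure} with $\alpha_1=1/(\eta+s)$ gives an $s$-set $L$ with
$$|C(L)\setminus\A|\leq|\A\setminus C(L)|<h.$$
Suppose that $\A\setminus C(L)$ contains $\eta$ sets. Outside their union there are $s$ disjoint $(k+1)$-sets, each containing one point of $L$. Each of these contains $k$ members of $C(L)$, and so at least $k-h\geq m$ members of $\A$. This gives a copy of $G$. Hence $|\A\setminus C(L)|\leq\eta-1$, which proves the upper bound.

Now let $G$ be complete multipartite and $n=\eta k+s(k+1)-1$. Add to $C(L)$ a family of $\eta$ pairwise disjoint $k$-sets avoiding $L$. Since $\KG_{n,k}[C(L)]$ is $s$-colorable, a copy of $G$ would place a whole part on the added sets, and so would use all of them for this part. Each of the other $s$ parts consists of at least two distinct $k$-sets, so it covers at least $k+1$ points. Different parts cover disjoint sets of points, so more than $n$ points would be needed. The family is therefore $G$-free, and it violates~\eqref{eq:main}.
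\end{proof}

For $K_{1,t}$, the ratio $k/n$ may tend to $1/2$. In place of Lemma~\ref{lem:stab} we use a special case of a removal lemma.

\begin{alphtheorem}[Das and Tran~\cite{DT}]\label{thm:DT}
There is an absolute constant $C$ with the following property. If $n>2k$ and $\A\subseteq\binom{[n]}k$ has $\binom{n-1}{k-1}$ members and at most $\beta\binom{n-1}{k-1}\binom{n-k-1}{k-1}$ disjoint pairs, then $|\A\setminus\S_i|\leq C\beta\frac n{n-2k}\binom{n-1}{k-1}$ for some $i$.
\end{alphtheorem}

\begin{proof}[Proof of Theorem~\ref{thm:star}]
For $n=2k+1$, the family $\binom{[2k]}k$ induces a perfect matching and is larger than a star. So $N(K_{1,t},k)\geq2k+2$.

By Theorems~\ref{thm:main} and~\ref{thm:kappa}, it remains to consider $2k+2\leq n\leq3k$. It suffices to show that every $K_{1,t}$-free $\A$ with exactly $\binom{n-1}{k-1}$ members is a star, since a larger family has a subfamily of this size that is not a star. Put $\Delta=\binom{n-k-1}{k-1}\geq\binom{k+1}2$. By Theorem~\ref{thm:DT} with $\beta=t/\Delta$, we may assume that $\B=\A\setminus\S_n$ has size $b=\omega\binom{n-1}{k-1}$ with $\omega=o(1)$. The family $\M=\{A\setminus\{n\}\colon A\in\S_n\setminus\A\}$ also has size $b$. Suppose that $b>0$.

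Consider the bipartite disjointness graph between $\binom{[n-1]}k$ and $\binom{[n-1]}{k-1}$. The $k$-sets have degree $\Delta$, and the second singular value is $\varrho\Delta$, where $\varrho^2=(k-1)/(n-k-1)$ (see, for example,~\cite{CEFL}). Every member of $\B$ has at least $\Delta-t$ neighbors in $\M$. The densities of $\M$ and $\B$ in their sides are $\omega$ and $\omega k/(n-k)$, and both are at least $\varrho^2\omega$. The expander mixing lemma gives
$$b(\Delta-t)\leq b\Delta\omega+\varrho\Delta b(1-\varrho^2\omega).$$
Since $1-\varrho\geq(1-\varrho^2)/2\geq1/(k+1)$, it follows that
$$\frac t\Delta\geq(1-\varrho)-\omega(1-\varrho^3)\geq(1-\varrho)(1-3\omega)\geq\frac{1-o(1)}{k+1}.$$
For large $k$ this contradicts $\Delta\geq\binom{k+1}2$. So $b=0$ and $\A=\S_n$.
\end{proof}

\end{document}
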